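\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Rex}{R_{\mathrm{ex}}}
\newcommand{\KL}{\mathrm{KL}}
\allowdisplaybreaks

\begin{document}
\title{The Rate of Exact Channel Simulation\\ via Interactive Communication Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
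\maketitle

\begin{abstract}
We study exact channel simulation by two terminals that observe correlated i.i.d.\ sources and communicate interactively. If a vanishing total variation error is allowed, the rate region has a computable characterization, due to Yassaee, Gohari and Aref. If no error is allowed, a single-letter answer is known for one message and no side information. The interactive exact problem includes the amortized zero-error communication complexity of a function. This quantity has had no characterization since Braverman and Minzer showed that it differs from external information complexity. We prove that it has no computable characterization: no algorithm approximates it to within any fixed number of bits. The result holds for total Boolean functions and sources of full support, with unlimited interaction or with any fixed number $r\ge9$ of rounds. The proof is a reduction from the undecidability theorem for subgroup tests.
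\end{abstract}

\section{Introduction}
A basic aim of information theory is to replace an optimization over long codes by a formula that can be evaluated. For the generation of dependent random variables, such formulas were found by Wyner \cite{wyner}, Bennett et al.\ \cite{bsst} and Cuff \cite{cuff}. Yassaee, Gohari and Aref \cite{yga} found one for simulating any two-terminal channel in $r$ rounds. Their theorem contains the interactive function computation region of Ma and Ishwar \cite{mi}. With unlimited interaction, the rate of computing a function is its internal information complexity \cite{mi,br}, which Braverman and Schneider showed to be computable \cite{bs}. The rate is the same for every fixed error probability in $(0,1)$ \cite{suruga}.

All of these results tolerate some error. The \emph{exact} problem tolerates none. It was posed for common information by Kumar, Li and El Gamal \cite{kle}, and was studied for one-way channel synthesis by Yu and Tan \cite{yt}. Yu recently gave single-letter solutions of both problems \cite{yu}. This suggests looking for an exact counterpart of the interactive theorem of \cite{yga}.

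For deterministic channels this is a known open question: what is the amortized zero-error communication complexity of a function? Ahlswede and Cai \cite{ac} solved several examples for worst-case length, and Kol et al.\ \cite{kmsy} showed that amortization can save a great deal. The internal information complexity is a lower bound and the external information complexity is an upper bound. Braverman conjectured that the upper bound is tight \cite{bsurvey}. Braverman and Minzer disproved this \cite{bm}, which left the right measure unknown.

In this paper we show that no computable measure is the right one. Given a Turing machine, we construct a Boolean function and a source whose zero-error rate reveals whether the machine halts. Undecidability is known for other coding problems, notably for network coding with many nodes \cite{li}. Here there are only two terminals, their interaction is unrestricted, and even approximation is impossible.

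Our source of undecidability is the work of Bowen, Chapman, Lubotzky and Vidick \cite{al1,al2}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{mip}. Several other ideas are borrowed. The use of correlated hints that lead the terminals to a zero-error certificate is in the spirit of \cite{bm}. Pointer chasing is the standard way to impose an order on a conversation \cite{nw}. Redrawing the inputs given the transcript is a form of the copy lemma \cite{zy}. We also use a wringing step as in \cite{ahlswede} and a separately convex potential as in \cite{mi2}.

Section \ref{sec:problem} defines the problem and Section \ref{sec:main} states the results. Section \ref{sec:ach} contains the construction and the achievability proof, and Section \ref{sec:conv} contains the converse. Three lemmas are proved in the appendices.

\textbf{Notation}: Logarithms are to base two, $h_b$ is the binary entropy function, and $d$ is the Hamming distance. We write $\odot$ for the coordinatewise product. The \emph{deficiency} of a pmf on a finite set is its divergence from the uniform pmf. We often use the following consequence of data processing: for any event $E$,
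\begin{equation}\label{eq:kl}
\KL(Q\|P)\ge Q(E)\log\frac1{P(E)}-1 .
\end{equation}

\section{Problem Statement}\label{sec:problem}
Terminals 1 and 2 observe $X_1^n$ and $X_2^n$, drawn i.i.d.\ from a pmf $q$ on a finite set $\cX_1\times\cX_2$. They have unlimited private and common randomness. A \emph{protocol} is a finite binary tree in which each internal node belongs to one terminal. That terminal sends the next bit as a function of its input and its randomness. We denote the transcript by $M$ and its first $t$ bits by $M^t$. At the end, terminal $i$ produces $Y_i^n$ from its input, its randomness and $M$. A protocol has $r$ rounds if every transcript consists of at most $r$ alternating messages, starting with terminal 1.

\begin{definition}
A protocol \emph{exactly simulates} a channel $q(y_1,y_2|x_1,x_2)$ if $(X_1^n,X_2^n,Y_1^n,Y_2^n)$ is i.i.d.\ with pmf $q(x_1,x_2)q(y_1,y_2|x_1,x_2)$. Let $C_n^{(r)}$ be the infimum of the expected length of $M$ over such protocols with $r$ rounds, where $r=\infty$ means no restriction. The \emph{exact simulation rate} is
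\[
\Rex^{(r)}=\lim_{n\to\infty}C_n^{(r)}/n .
\]
The limit exists by subadditivity. When $Y_1=Y_2=f(X_1,X_2)$ we write $\Rex^{(r)}(f,q)$.
\end{definition}

\begin{remark}\label{rem:det}
Suppose that $q$ has full support. Exact simulation of $f$ then means that both terminals compute all $n$ values correctly on every input. Thus $\Rex^{(\infty)}(f,q)$ is the amortized zero-error communication complexity of $f$ under $q$. Fixing the randomness shows that deterministic protocols suffice.
\end{remark}

\section{Main Results}\label{sec:main}
\begin{theorem}[Zero-error computation]\label{thm:main}
There is an algorithm that takes a Turing machine and a positive integer $\Delta$, and outputs a function $f:\cX_1\times\cX_2\to\{0,1\}$, a rational pmf $q$ of full support and an integer $R$, such that
\begin{enumerate}
\item if the machine halts, then $\Rex^{(9)}(f,q)\le R$;
\item if the machine does not halt, then $\Rex^{(\infty)}(f,q)\ge R+\Delta$.
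\end{enumerate}
\end{theorem}

\begin{corollary}[No computable characterization]\label{cor:main}
Let $9\le r\le\infty$, and let $\widehat R(f,q)$ be any computable real-valued function. Then $|\Rex^{(r)}(f,q)-\widehat R(f,q)|$ is unbounded over Boolean functions $f$ and rational pmfs $q$ of full support.
\end{corollary}
\begin{proof}
If the difference were at most $B$, Theorem \ref{thm:main} with $\Delta>2B$ would decide the halting problem.
\end{proof}

\begin{corollary}[Block length]
There is no computable function $n(f,q)$ such that $C_n^{(\infty)}/n\le\Rex^{(\infty)}(f,q)+1$ always holds for $n=n(f,q)$.
\end{corollary}
\begin{proof}
A finite search over deterministic protocols computes $C_n^{(\infty)}$. Apply Corollary \ref{cor:main}.
\end{proof}

\subsection{Scope of the Result}
The following observations place Theorem \ref{thm:main} next to the known positive results.
\begin{enumerate}
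\item In \cite{yga} the cost of a code is the sum of the entropies of its messages. Our proof covers this convention too. The converse bounds the entropy of the transcript, and the protocol of Section \ref{sec:ach} is deterministic and has fixed-length messages except on a rare event. So, for $r\ge9$ and any rate of common randomness, the computable region of \cite[Theorem 1]{yga} has no computable exact counterpart.
\item Correlation is essential. For independent inputs the internal and external information complexities coincide, and both equal the zero-error rate.
\item The alphabets grow with the machine, and the gap is additive. We make no claim about fixed alphabets, about $r\le8$, or about the amortized worst-case length studied in \cite{fknn}.
\end{enumerate}

\section{Achievability}\label{sec:ach}
\subsection{Wiring systems}
\subsubsection{Description of the proof technique}
The transcript of a zero-error protocol must prove the answer to an outsider. We use this to make the terminals publish pairs $(z^+,z^-)$ of $L$-bit strings. There are two kinds of requirement on a pair, and we call both \emph{wires}. Each wire carries a sign that is known only to the terminals.
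\begin{itemize}
\item On a \emph{supply wire} with sign $c$, the string $z^{c}$ must equal a fresh secret string. The other string is free.
\item On a \emph{demand wire} with sign $b$, the string $z^{-b}$ must equal a fresh secret string. The string $z^b$ must be chosen before that secret is known.
\end{itemize}
If $b=c$, then one pair can serve both wires. It costs $2L$ bits and reveals nothing about the sign. The two wires may belong to different instances, so a good code matches the wires of a block among themselves. We choose the signs so that such a matching encodes a finite permutation action.

The converse must handle codes that have no visible matching and that advance the instances in any order. There we compare two inputs with the same transcript. We show that they cannot differ on many more demand wires than supply wires, and this inequality is enough to recover the permutations.

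\subsubsection{Main tools}
\begin{theorem}[\cite{al1,al2}]\label{thm:al}
Given a Turing machine, one can compute a finitely generated free group, a finite set $\cW$ of its elements, a family $\cQ$ of subsets of $\cW$, and a rational $\delta>0$ with the following property. In an action of the group on a finite set, say that a point $\omega$ passes if $\{w\in\cW:w\omega=\omega\}\in\cQ$. If the machine halts, then there is a finite action in which every point passes. Otherwise, in every finite action, a fraction at least $\delta$ of the points fail.
\end{theorem}
This is the main theorem of \cite{al2} combined with the completeness and soundness of the reduction from tailored games to subgroup tests in \cite{al1}. The set $\cW$ consists of the words in the challenges of the test, and $\cQ$ consists of the patterns that pass every challenge of positive probability.

\begin{definition}
A \emph{wiring system} consists of a set of states $\cA\subseteq\{\pm1\}^m$, a surjective map $u:\cA\to\{\pm1\}^{m_0}$, and two maps $b,c:\cA\to\{\pm1\}^k$. We call $u(a)$, $b(a)$ and $c(a)$ the \emph{coins}, \emph{demands} and \emph{supplies} of the state $a$. The maps act on sequences letter by letter.

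The system is \emph{solvable} if, for some $n_0$, there are a map $F:\{\pm1\}^{m_0n_0}\to\cA^{n_0}$ and a permutation $\varphi$ of $[1:n_0]\times[1:k]$ with the following property. For every $u^{n_0}$, the sequence $a^{n_0}=F(u^{n_0})$ has coins $u^{n_0}$, and $c_i(a_j)=b_{i'}(a_{j'})$ whenever $\varphi(j,i)=(j',i')$.
\end{definition}

\begin{definition}
An \emph{$\epsilon$-solution} is a pair of finite random variables $(M,A^n)$, with $A^n\in\cA^n$, such that $U^n=u(A^n)$ is uniform,
\begin{equation}\label{eq:secret}
I(U^n;M)\le\epsilon n,
\end{equation}
and
\begin{equation}\label{eq:dist}
\E\big[d(b(A^n),b(A'^n))-d(c(A^n),c(A'^n))\big]\le\epsilon n
\end{equation}
for every jointly distributed $A'^n$ such that $(M,A'^n)$ has the same pmf as $(M,A^n)$.
\end{definition}

\begin{lemma}\label{le:wiring}
Given a Turing machine, one can compute a wiring system and a rational $\epsilon\in(0,1)$ such that the system is solvable if the machine halts, and has no $\epsilon$-solution otherwise.
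\end{lemma}
Appendix \ref{apx:wiring} derives this lemma from Theorem \ref{thm:al}.

\subsection{The construction}\label{sec:constr}
Take the wiring system and the number $\epsilon$ of Lemma \ref{le:wiring}. Let $L$ and $\ell$ be the integers given by Lemma \ref{le:near} below, and put
\[
\mathbb B=\{0,1\}^L,\qquad \cV=\{0,1\}^\ell,\qquad \Sigma=\{\pm1\}^m\times\mathbb B^k,\qquad \sigma=\log|\Sigma|=m+kL,\qquad R^*=2(3\ell+\sigma).
\]
Elements of $\cV$ are \emph{pointers}, and elements of $\mathcal C=\cA\times\mathbb B^k$ are \emph{commitments}.

\underline{The search problem.} An instance has coins $U\in\{\pm1\}^{m_0}$ and two \emph{cells}, a supply cell and a demand cell. Each cell $p$ has a key table $K_p:\cV\to\Sigma$ and three pointer tables
\[
T_{p,i}:\mathcal C\times\cV^{i-1}\to\cV,\qquad i=1,2,3 .
\]
The coins and all table entries are independent and uniform. Both terminals know the coins and the key tables. Terminal 1 also knows $T_{p,1}$ and $T_{p,3}$, and terminal 2 also knows $T_{p,2}$.

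A \emph{certificate} $z$ specifies, for each of the two cells $p$, pointers $s_{p,1},s_{p,2},s_{p,3}$, a vector $\mathrm{tag}_p\in\{\pm1\}^m$, and pairs $(z_{p,i}^+,z_{p,i}^-)\in\mathbb B^2$ for $i\in[1:k]$. Let $\cZ$ be the set of certificates. A certificate and a state $a$ determine a commitment $\alpha_p\in\mathcal C$ and a key $\kappa_p\in\Sigma$ for each cell:
\begin{align*}
\text{supply cell:}\quad&\alpha_p(z,a)=(a,0), &\kappa_p(z,a)&=\big(\mathrm{tag}_p\odot a,\ (z_{p,i}^{c_i(a)})_i\big),\\
\text{demand cell:}\quad&\alpha_p(z,a)=\big(a,(z_{p,i}^{b_i(a)})_i\big), &\kappa_p(z,a)&=\big(\mathrm{tag}_p\odot a,\ (z_{p,i}^{-b_i(a)})_i\big).
\end{align*}
Terminal 1 \emph{accepts} $z$ if there is a state $a$ with $u(a)=U$ such that, for both cells,
\begin{equation}\label{eq:accept}
K_p[s_{p,3}]=\kappa_p(z,a),\qquad T_{p,i}[\alpha_p(z,a),s_{p,1},\dots,s_{p,i-1}]=s_{p,i}
\end{equation}
holds for $i=1,3$. Acceptance by terminal 2 is defined in the same way with $i=2$. The first equation in \eqref{eq:accept} determines $a$. So if both terminals accept, they do so with the same state.

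A certificate accepted by both terminals always exists: choose any state with coins $U$, follow the pointers from $(a,0)$ in both cells, and fill in the rest. A \emph{search protocol} for $n$ instances is a deterministic protocol whose transcript alone determines, for every instance, a certificate that both terminals accept.

\underline{The function.} Let $\nu=\lceil2(\Delta+2)/\epsilon\rceil$. Let $B_0$ be the number of bits that describe $\nu$ instances, and let $\Lambda=B_0+2\log|\cZ^\nu|$. The input $x_i$ of terminal $i$ consists of its data for $\nu$ instances and a table $\Phi_i:\cZ^\nu\to\{0,1\}^\Lambda$. Each terminal now has its own copy of the coins and key tables, and the copies may differ. Let $\cZ_i(x_i)\subseteq\cZ^\nu$ be the set of tuples of certificates that terminal $i$ accepts using its own copy. Define
\[
f(x_1,x_2)=1\iff \Phi_1[z]=\Phi_2[z]\ \text{ for some } z\in\cZ_1(x_1)\cap\cZ_2(x_2).
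\]

\underline{The source.} Call the coins, the key tables and $\Phi_i$ the \emph{shared part} of $x_i$. Under $q_0$ the two shared parts are equal, and all else is uniform and independent. Let
\[
q=(1-\eta)q_0+\eta\cdot(\text{uniform pmf on }\cX_1\times\cX_2).
\]
Put $\bar R=\Lambda+\nu R^*$, $R=\bar R+1$ and $B=\log|\cX_1\times\cX_2|$. We choose a rational $\eta\in(0,1/4)$ such that
\begin{equation}\label{eq:eta}
2h_b(2\eta)+4\eta B+3\eta\le1,\qquad \eta(\bar R+\Delta+2)\le1 .
\end{equation}

\subsection{Achievability proof of Theorem \ref{thm:main}}
Suppose that the machine halts, and let $(n_0,F,\varphi)$ solve the wiring system. The proof has two parts. The first solves the search problem at rate $R^*$, and the second uses this to compute $f$.

\emph{Part (1) of the proof: Protocol A.} Given $n_0$ instances, both terminals compute $a^{n_0}=F(U^{n_0})$ and proceed as follows.
\begin{itemize}
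\item In rounds 1 to 3 they announce the three pointers of each supply cell, using the commitment $(a_j,0)$ in instance $j$. Both read the key at the last pointer. Let $v_{j,1},\dots,v_{j,k}\in\mathbb B$ be its strings.
\item In rounds 3 to 5 they do the same in each demand cell, using the commitment $(a_j,(v_{\varphi^{-1}(j,i)})_i)$. Let $v'_{j,1},\dots,v'_{j,k}$ be the strings of the resulting key.
\item In round 5, terminal 1 also sends the tags required by \eqref{eq:accept}. For each $(j,i)$ it sends one pair, with $v_{j,i}$ in position $c_i(a_j)$ and $v'_{\varphi(j,i)}$ in the other position.
\end{itemize}
This pair is entered both at supply wire $(j,i)$ and at demand wire $\varphi(j,i)$. The two wires have the same sign, so \eqref{eq:accept} holds. The cost per instance is $6\ell+2m+2kL=R^*$. Note that terminal 1 accepts the resulting certificates whatever terminal 2 sends.

\emph{Part (2) of the proof: Protocol B.} Consider $n$ inputs to $f$, where $n_0$ divides $n$.
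\begin{itemize}
\item In round 1, terminal 1 sends a random bin index of its $n$ shared parts, at rate $h_b(2\eta)+2\eta B+\eta$. Terminal 2 chooses a sequence in this bin that differs from its own shared parts in at most $2\eta n$ positions. If there is none, it chooses its own sequence. By the law of large numbers and the union bound, this estimate is correct with probability tending to one. We fix a binning with this property.
\item In round 2, terminal 2 lists the positions where the estimate differs from its own sequence, and sends its inputs at those positions. In round 3, terminal 1 returns the values of $f$ there. Together these cost rate at most $h_b(2\eta)+2\eta B+2\eta$.
\item In rounds 3 to 7 they run Protocol A in parallel on all $\nu n$ instances, with terminal 2 using its estimate. Terminal 1 appends $\Phi_1[z]$ at each position, where $z\in\cZ^\nu$ is the tuple obtained there.
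\item In round 8, terminal 2 checks that $z\in\cZ_2(x_2)$ and $\Phi_2[z]=\Phi_1[z]$ at every unlisted position, and reports the result. If the check succeeds, both terminals output $1$ at these positions. Otherwise terminal 2 sends its whole input, and terminal 1 returns all the values in round 9.
\end{itemize}
The outputs are correct on every input. The check succeeds whenever the estimate is correct, so the last two rounds have expected length $o(n)$. By \eqref{eq:eta}, the rate is at most $\bar R+1=R$. This proves the first statement of Theorem \ref{thm:main}.

\section{Converse}\label{sec:V}\label{sec:conv}
We first show that a search protocol of rate close to $R^*$ gives an $\epsilon$-solution. We then show that every zero-error protocol for $f$ contains a search protocol.

\subsection{Mutual information bounds}
Fix a search protocol for $n$ instances with
\begin{equation}\label{eq:cheap}
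H(M)\le n(R^*+\epsilon/2).
\end{equation}
Pad the transcripts with zeros so that they have the same length. There are $N=2n$ cells. Let $K$ denote all the key tables, let $W=(U^n,K)$, let $T_p=(T_{p,1},T_{p,2},T_{p,3})$, and let $T=(T_p)_p$.

The transcript determines the pointers $S_{p,i}$. The pair $(M,W)$ also determines the states $A^n$ and the commitments $\alpha_p$. Write
\[
\theta_{p,i}=(\alpha_p,S_{p,1},\dots,S_{p,i}),\qquad\text{so that}\qquad T_{p,i}[\theta_{p,i-1}]=S_{p,i}.
\]
We say that these three entries of $T_p$ are \emph{on the path}. Since $(M,W)$ determines their addresses and values, for every set $\mathcal J$ of cells we have
\[
\cD(\mathcal J):=H(T_{\mathcal J})-3\ell|\mathcal J|-H(T_{\mathcal J}|M,W)\ge0 .
\]
Now $H(M)=I(M;W)+3\ell N+\cD([1:N])$. Also, $(M,A^n)$ determines one entry of each key table, so $I(M;W)\ge N\sigma-mn$. With \eqref{eq:cheap} this gives
\begin{equation}\label{eq:basic}
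\cD([1:N])\le mN,\qquad I(W;M)\le N\sigma+\epsilon n/2,\qquad I(W;M,A^n)\le N(\sigma+m)\le2\sigma N .
\end{equation}

Fix $\gamma\in(0,1/18]$ and put $D=2m\gamma^{-4}$. Below, ``$\ell$ large'' means that $\ell$ exceeds a computable function of $\gamma$ and $\sigma$. For $i\in\{1,2\}$, let $\tau_{p,i}$ be the first time $t$ at which
\[
\PP(T_{p,i}[\theta]=s\mid W,M^t)>1-\gamma\quad\text{for some address $\theta$ and some value $s$.}
\]
This happens by the end of the protocol. Let $\hat\theta_{p,i}$ be the lexicographically first such pair $(\theta,s)$. It is a guess for $\theta_{p,i}$, and it is a function of $(W,M^{\tau_{p,i}})$. Define
\[
V_{p,i}=T_{p,i+1}[\hat\theta_{p,i}].
\]
If the guess is right, then $V_{p,i}=S_{p,i+1}$. The next two lemmas say that the guess is usually right and that the next pointer is still unpredictable at that time. They are proved in Appendix \ref{apx:mi}.

\begin{lemma}\label{le:timing}
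For $\ell$ large there is a set $\cI$ of at least $(1-\gamma)N$ cells such that, for $p\in\cI$ and $i\in\{1,2\}$,
\begin{enumerate}
\item $\PP(\hat\theta_{p,i}\ne\theta_{p,i})\le2\gamma$;
\item with probability at least $1-\gamma$, the pmf of $V_{p,i}$ given $(W,M^{\tau_{p,i}},T_{\cI\setminus\{p\}})$ has deficiency at most $m\gamma^{-3}$.
\end{enumerate}
\end{lemma}

For fixed $i$, order the cells of $\cI$ by $\tau_{p,i}$, breaking ties by index, and call this random order $\prec$. The \emph{history} of $p$ is
\[
\mathsf H_{p,i}=\big(W,\ M^{\tau_{p,i}},\ (V_{p',i})_{p'\prec p}\big).
\]
It determines which cells precede $p$, and in what order. Hence, when we apply the chain rule along $\prec$, we may index the terms by the cells instead of by their ranks.

\begin{lemma}\label{le:bet}
Fix $i\in\{1,2\}$, and let $\Psi$ be jointly distributed with $(W,T)$. For $p\in\cI$, let $\cL_p\subseteq\cV$ and $\lambda_p\in[0,\lambda]$ be functions of $(\mathsf H_{p,i},\Psi)$ with $|\cL_p|\le2^{\ell-\lambda_p}$. Then
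\[
\E\sum_{p\in\cI}\lambda_p\mathbf 1\{V_{p,i}\in\cL_p\}\le I(\Psi;T|W)+N(D+1+2\gamma\lambda).
\]
\end{lemma}

\subsection{Nearly optimal search protocols}
\begin{lemma}\label{le:near}
Given a wiring system and a rational $\epsilon\in(0,1)$, one can compute $L$ and $\ell$ such that, for every $n$ and every search protocol satisfying \eqref{eq:cheap}, the pair $(M,A^n)$ is an $\epsilon$-solution.
\end{lemma}
\begin{proof}
Take any joint pmf of $(M,A^n,A'^n)$ as in \eqref{eq:dist}. Draw $(W,T)$ from its conditional pmf given $(M,A^n)$. Independently, draw $(W',T')$ in the same way given $(M,A'^n)$. We obtain two runs of the protocol. Each has the correct distribution, and they have the same transcript, and hence the same certificates. Primes refer to the second run. By \eqref{eq:basic} and data processing,
\begin{equation}\label{eq:cross}
I(W;W',T')\le N(\sigma+m),\qquad I(W';W,T)\le N(\sigma+m).
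\end{equation}

\underline{Step 1: The second run commits in time.} We claim that, for $\ell$ large, there are guesses $\tilde\alpha'_p$, each a function of $(W,W',M^{\tau_{p,2}})$, such that
\begin{equation}\label{eq:intime}
\sum_{p\in\cI}\PP(\tilde\alpha'_p\ne\alpha'_p)\le9\gamma N .
\end{equation}
Apply Lemma \ref{le:bet} to the second run with $i=1$, $\Psi=W$ and $\lambda_p=\ell$. If $\tau_{p,2}\le\tau'_{p,1}$, let $\cL_p$ consist of the last coordinate of $\hat\theta_{p,2}$. Otherwise let it be empty. By \eqref{eq:cross}, we get $\sum_p\PP(V'_{p,1}\in\cL_p)\le3\gamma N$ for $\ell$ large.

If $\tau_{p,2}\le\tau'_{p,1}$ and both $\hat\theta_{p,2}$ and $\hat\theta'_{p,1}$ are right, then $V'_{p,1}=S_{p,2}\in\cL_p$. Therefore $\sum_p\PP(\tau_{p,2}\le\tau'_{p,1})\le7\gamma N$. When $\tau'_{p,1}<\tau_{p,2}$, take $\tilde\alpha'_p$ to be the commitment in $\hat\theta'_{p,1}$, and otherwise take a fixed commitment. This proves \eqref{eq:intime}.

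From now on we write $\tau_p,V_p,\mathsf H_p$ for $\tau_{p,2},V_{p,2},\mathsf H_{p,2}$, and $\prec$ for the corresponding order.

\underline{Step 2: Proof of \eqref{eq:dist}.} For commitments $\alpha,\alpha'$ with states $a,a'$, define
\begin{align*}
\Pi_p(\alpha,\alpha')&=\big\{(\kappa_p(z,a),\kappa_p(z,a')):\ z\in\cZ,\ \alpha_p(z,a)=\alpha,\ \alpha_p(z,a')=\alpha'\big\}\subseteq\Sigma^2,\\
\beta_p(\alpha,\alpha')&=\begin{cases}\sigma-L\,d(c(a),c(a'))&\text{for a supply cell,}\\ \sigma+L\,d(b(a),b(a'))&\text{for a demand cell.}\end{cases}
\end{align*}
Then $1\le\beta_p\le2\sigma$ and $|\Pi_p|\le2^{2\sigma-\beta_p}$. To see the second bound, count the free bits in a pair of keys. The tag contributes $m$ bits, and a wire on which the two signs agree contributes $L$ bits. A supply wire on which they differ contributes $2L$ bits. A demand wire on which they differ contributes none, because the two commitments fix both of its strings.

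Call $p$ \emph{balanced} if every element of $\Sigma^2$ equals $(K_p[s],K'_p[s])$ for at most $2^{\ell-2\sigma+1}$ pointers $s$. For independent tables, Chebyshev's inequality shows that this fails with probability at most $2^{4\sigma-\ell}$. The tables $K_p$ are independent, so $\sum_pI(K_p;K'_p)\le I(W;W')\le2\sigma N$. By \eqref{eq:kl}, the expected number of unbalanced cells is at most $(2\sigma+1)N/(\ell-4\sigma)\le\gamma N$ for $\ell$ large.

Apply Lemma \ref{le:bet} with $i=2$ and $\Psi=W'$. Evaluate $\Pi_p$ and $\beta_p$ at the commitment in $\hat\theta_{p,2}$ and at $\tilde\alpha'_p$. Take $\lambda_p=\beta_p-1$ and
\[
\cL_p=\{s:(K_p[s],K'_p[s])\in\Pi_p\}\ \text{ if $p$ is balanced},\qquad \cL_p=\emptyset\ \text{ otherwise}.
\]
If $p\in\cI$ is balanced and both guesses are right, then $V_p=S_{p,3}\in\cL_p$, since the two runs have the same certificate. The expected number of other cells is at most $13\gamma N$. Hence
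\[
\E\sum_{p=1}^N\beta_p(\alpha_p,\alpha'_p)-N-26\gamma\sigma N\le N(\sigma+m)+N(D+1+4\gamma\sigma).
\]
The expectation on the left equals $N\sigma$ plus $L$ times the left side of \eqref{eq:dist}. So the left side of \eqref{eq:dist} is at most $N(m+D+2+30\gamma\sigma)/L$. Take $\gamma=\epsilon/(120(k+1))$ and then $L=\lceil4(m+D+2)/\epsilon\rceil$. Since $\sigma\le(k+1)L$, we obtain \eqref{eq:dist} for $\ell$ large.

\underline{Step 3: Proof of \eqref{eq:secret}.} Now $L$ and $\sigma$ are fixed. We use a new value of $\gamma$, to be chosen at the end, and we take $A'^n$ independent of $A^n$ given $M$. Then $(W',T')-M-(W,T)$ is a Markov chain. We abbreviate $U'^n,A'^n$ to $U',A'$, and write $A'_p$ for the state of the instance that contains cell $p$. For $p\in\cI$ let $G_p=K'_p[V_p]$, and let $G=(G_p)_{p\in\cI}$.

The event $V_p=S_{p,3}$ is determined by $(W,T)$. On this event, $G_p$ is a function of $(M,A'_p)$. Thus
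\begin{equation}\label{eq:G}
H(G_p|W,T,A'_p)\le2\gamma\sigma .
\end{equation}
We bound $\Xi=I(K';T,A',G\mid W,U')$ in two ways. By the Markov chain and \eqref{eq:G},
\begin{equation}\label{eq:upper}
\Xi\le I(K';M|U')+H(A'|W,T,U')+2\gamma\sigma N .
\end{equation}
For the lower bound, go through the cells in the order $\prec$. At cell $p$ reveal $M^{\tau_p}$, then $A'_p$, and then $(V_p,G_p)$. Put $\mathsf F_p=(\mathsf H_p,U',(A'_{p'},G_{p'})_{p'\prec p})$ and $\mathsf F_p^+=(\mathsf F_p,A'_p)$. The chain rule gives
\begin{equation}\label{eq:lower}
\Xi\ge\sum_{p\in\cI}I(K';A'_p|\mathsf F_p)+\sum_{p\in\cI}I(K';V_p,G_p|\mathsf F_p^+).
\end{equation}

Consider the first sum. Expand $H((A'_p,G_p)_{p\in\cI}|W,T,U')$ along $\prec$ and use \eqref{eq:G}. Since at most $\gamma N$ instances have no cell in $\cI$, we get
\[
H(A'|W,T,U')\le\sum_{p\in\cI}H(A'_p|\mathsf F_p)+2\gamma\sigma N+\gamma mN .
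\]
The pair $(\mathsf F_p,K')$ determines $\tilde\alpha'_p$. So Fano's inequality and \eqref{eq:intime} give $\sum_pH(A'_p|\mathsf F_p,K')\le N(h_b(9\gamma)+9\gamma m)$. Therefore
\begin{equation}\label{eq:first}
\sum_{p\in\cI}I(K';A'_p|\mathsf F_p)\ge H(A'|W,T,U')-N\big(12\gamma\sigma+h_b(9\gamma)\big).
\end{equation}

For the second sum, let $\pi_p(s,\kappa)=\PP(K'_p[s]=\kappa\mid\mathsf F_p^+)$. Given $(V_p,G_p)=(s,\kappa)$, the event $K'_p[s]=\kappa$ is certain. Hence
\[
I(K';V_p,G_p|\mathsf F_p^+)\ge\E\log\frac1{\pi_p(V_p,G_p)}.
\]
Let $\cL_p=\{s:\max_\kappa\pi_p(s,\kappa)>(1+\gamma)2^{-\sigma}\}$, and put $\Psi=(A',G)$, so that $H(\Psi)\le2\sigma N$. By Pinsker's inequality, $\pi_p(s,\cdot)$ has deficiency at least $\gamma^24^{-\sigma}$ for each $s\in\cL_p$. The tables $K'_p$ are independent and uniform, so
\[
\gamma^24^{-\sigma}\sum_p\E|\cL_p|\le\sum_pI(K'_p;\mathsf F_p^+)\le I(K';W,T,\Psi)\le4\sigma N .
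\]
For $\ell$ large, the expected number of cells with $|\cL_p|>2^{\ell/2}$ is therefore at most $\gamma N$. Replace those lists by empty ones and apply Lemma \ref{le:bet} with $\lambda_p=\ell/2$. For the original lists this gives $\sum_p\PP(V_p\in\cL_p)\le4\gamma N$. Consequently
\begin{equation}\label{eq:second}
\sum_{p\in\cI}I(K';V_p,G_p|\mathsf F_p^+)\ge(1-5\gamma)N\big(\sigma-\log(1+\gamma)\big)\ge N\sigma-7\gamma\sigma N .
\end{equation}

Equations \eqref{eq:upper}--\eqref{eq:second} show that $I(K';M|U')\ge N\sigma-N(21\gamma\sigma+h_b(9\gamma))$. The two runs have the same distribution, so \eqref{eq:basic} gives
\[
I(U^n;M)=I(W;M)-I(K;M|U^n)\le\epsilon n/2+2n\big(21\gamma\sigma+h_b(9\gamma)\big).
\]
Choose $\gamma$ so that the right side is at most $\epsilon n$. Finally, choose $\ell$ large for both values of $\gamma$. No choice depends on $n$ or on the protocol.
\end{proof}

\subsection{From zero-error computation to search}
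Suppose that the machine does not halt. By Lemmas \ref{le:wiring} and \ref{le:near}, every search protocol for $n$ instances has $H(M)>n(R^*+\epsilon/2)$.

\begin{lemma}\label{le:decision}
Every deterministic protocol that computes $n$ values of $f$ correctly on all inputs has $H(M)\ge n(\bar R+\Delta+2)$ under $q_0^n$.
\end{lemma}
\begin{proof}
Under $q_0$ we have $f=1$ and $\Phi_1=\Phi_2=:\Phi$. Fix a transcript of positive probability. The inputs that produce it form a rectangle. The two terminals have equal outputs on this rectangle, so the output is constant there, and all $n$ values are $1$.

Fix a position $j$, and let $\Omega$ be the set of input pairs at position $j$ that have positive probability given the transcript. For $\omega=(x_1,x_2)\in\Omega$ put
\[
E_i(\omega)=\{(z,\Phi[z]):z\in\cZ_i(x_i)\},\qquad E_i^*=\bigcap_{\omega\in\Omega}E_i(\omega).
\]
By the rectangle property, $E_1(\omega)$ meets $E_2(\omega')$ for all $\omega,\omega'\in\Omega$. Call $j$ \emph{settled} if $E_1^*$ meets $E_2^*$. In that case the transcript determines a tuple of certificates that both terminals accept. It also determines one entry of $\Phi$, so $\Phi$ has conditional deficiency at least $\Lambda$.

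If $j$ is not settled, we claim that this deficiency is at least $2\Lambda-2\log|\cZ^\nu|=\Lambda+B_0$. If both $E_1^*$ and $E_2^*$ are nonempty, then two entries of $\Phi$ are determined. Otherwise, by symmetry, let $E_2^*$ be empty. Fix $\omega_0\in\Omega$, and for each $e\in E_2(\omega_0)$ choose $\omega_e$ with $e\notin E_2(\omega_e)$. Every $E_1(\omega)$ contains some $e\in E_2(\omega_0)$ and some $e'\in E_2(\omega_e)$, and $e'\ne e$. So the graph of $\Phi$ contains one of at most $|\cZ^\nu|^2$ fixed two-element sets. This proves the claim.

Let $\bar n$ be the expected number of unsettled positions. The tables at different positions are independent, so $I(M;\Phi^n)\ge n\Lambda+\bar nB_0$. Extend the protocol by announcing all $\nu$ instances at each unsettled position. The extended transcript $M^+$ satisfies
\[
H(M^+|\Phi^n)\le H(M|\Phi^n)+\bar nB_0\le H(M)-n\Lambda .
\]
For each value of $\Phi^n$, the extended protocol is a search protocol for $\nu n$ instances. Hence $H(M)\ge n\Lambda+\nu n(R^*+\epsilon/2)\ge n(\bar R+\Delta+2)$.
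\end{proof}

Now take a deterministic zero-error protocol with inputs drawn from $q^n$. Condition on the set of positions drawn from the uniform component of $q$, and on the inputs at those positions. Lemma \ref{le:decision} applies to the remaining positions, whose expected number is $(1-\eta)n$. The transcripts are prefix-free, so their expected length is at least
\[
H(M)\ge(1-\eta)n(\bar R+\Delta+2)\ge n(R+\Delta),
\]
by \eqref{eq:eta}. In view of Remark \ref{rem:det}, this completes the proof of Theorem \ref{thm:main}.

\appendix
\section{Proofs of the mutual information bounds}\label{apx:mi}
\subsection{Proof of Lemma \ref{le:timing}}
Start with all cells, and repeatedly remove a cell whose removal lowers $\cD$ by more than $m/\gamma$. By \eqref{eq:basic}, at most $\gamma N$ cells are removed. Let $\cI$ be the remaining set, and fix $p\in\cI$.

Let $\delta_t(i,\theta)$ be the deficiency of the entry $T_{p,i}[\theta]$ given $(W,M^t,T_{\cI\setminus\{p\}})$. Let $w_i$ be the sum of these deficiencies at the final time, over all entries of $T_{p,i}$ that are off the path. Subadditivity of entropy gives
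\[
\E w_i\le\cD(\cI)-\cD(\cI\setminus\{p\})\le m/\gamma .
\]

For the first statement, write $\hat\theta_{p,i}=(\theta,s)$. By the definition of $\tau_{p,i}$, we have $T_{p,i}[\theta]\ne s$ with probability at most $\gamma$. If $T_{p,i}[\theta]=s$ and the guess is wrong, then this entry is off the path. Conditioning on $(W,M,T_{\cI\setminus\{p\}})$ and using \eqref{eq:kl}, we see that this has probability at most $(\E w_i+1)/\ell$. This is at most $\gamma$ for $\ell$ large.

For the second statement we use the rectangle property. Given $(W,M^t)$, the pointer tables of terminal 1 are independent of those of terminal 2, and the next bit changes only the conditional pmf of its sender's tables. Let $T^\circ$ be the part of $T_{\cI\setminus\{p\}}$ held by the owner of $T_{p,i+1}$, and let $\mathcal H_t$ be the $\sigma$-field generated by $(W,M^t,T^\circ)$. For fixed $(\theta,s)$ consider
\[
P_t=\PP(T_{p,i}[\theta]\ne s\mid W,M^t),\qquad \delta_t=\delta_t(i+1,(\theta,s)).
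\]
The tables $T_{p,i}$ and $T_{p,i+1}$ have different owners. So neither quantity changes if its conditioning is replaced by $\mathcal H_t$. Thus $P_t$ is an $\mathcal H_t$-martingale, and $\delta_t$ is an $\mathcal H_t$-submartingale by convexity. At each step, the identity of the sender tells us that one of the two stays fixed. Hence $P_t\delta_t$ is a submartingale.

At the final time $P_t\delta_t\le w_{i+1}$, because $P_t=0$ if the entry $T_{p,i+1}[\theta,s]$ is on the path. It follows that
\[
P_t\delta_t\le\E[w_{i+1}|\mathcal H_t]\qquad\text{for all $t$ and all $(\theta,s)$.}
\]
By Doob's inequality, with probability at least $1-\gamma$ the right side is at most $m\gamma^{-2}$ for all $t$. On this event take $(\theta,s)=\hat\theta_{p,i}$ and $t=\tau_{p,i}-1$. Then $P_t\ge\gamma$ by the minimality of $\tau_{p,i}$. The next bit changes $P_t$, so it leaves $\delta_t$ unchanged. Therefore $\delta_{\tau_{p,i}}\le m\gamma^{-3}$.

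\subsection{Proof of Lemma \ref{le:bet}}
We drop the index $i$. Let $P_p$ be the pmf of $V_p$ given $\mathsf H_p$, and let $Q_p$ be its pmf given $(\mathsf H_p,\Psi)$. The histories increase along $\prec$ and are functions of $(W,T)$. So the chain rule gives
\[
\sum_{p\in\cI}\E\,\KL(Q_p\|P_p)\le I(\Psi;T|W).
\]
The set $\mathcal B_p=\{s:P_p(s)>2^{D-\ell}\}$ has at most $2^{\ell-D}$ elements, and it is a function of $(W,M^{\tau_p},T_{\cI\setminus\{p\}})$. By Lemma \ref{le:timing} and \eqref{eq:kl},
\[
\PP(V_p\in\mathcal B_p)\le\gamma+(m\gamma^{-3}+1)/D\le2\gamma .
\]
Since $P_p(\cL_p\setminus\mathcal B_p)\le2^{D-\lambda_p}$, inequality \eqref{eq:kl} also gives
\[
\lambda_pQ_p(\cL_p\setminus\mathcal B_p)\le\KL(Q_p\|P_p)+D+1 .
\]
Take expectations, add $2\gamma\lambda$ for the event $V_p\in\mathcal B_p$, and sum over $p$.

\section{Proof of Lemma \ref{le:wiring}}\label{apx:wiring}
We use two published results.
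\begin{itemize}
\item \emph{Marton's inequality} \cite{marton}. A pmf on $\{\pm1\}^t$ with deficiency $\delta$ can be coupled with the uniform pmf so that the expected Hamming distance is at most $\sqrt{t\delta}$.
\item \emph{The Friedgut--Kalai--Naor theorem} \cite{fkn}. There is an absolute constant $C$ such that, for every $y:\{\pm1\}^t\to\{\pm1\}$, some signed coordinate $\pm\xi_j$ satisfies $\PP(y(\xi)\ne\pm\xi_j)\le C\sum_{|S|\ne1}\hat y(S)^2$. Here $\xi$ is uniform and $\hat y(S)$ are the Fourier coefficients.
\end{itemize}
Throughout this appendix, the constants in $O(\cdot)$ are computable from the data of Theorem \ref{thm:al}.

\subsection{A monotone test}
We first remove the conditions that require a word to move a point. Add to the free group new generators $J$ and $h_i$, $i\in[1:2|\cW|+1]$. Let $\cG$ be a finite set of reduced words that is closed under subwords and contains the generators, their inverses, $\cW$, and all elements $w^{-1}J^{-1}h_iw$ with $w\in\cW$. Let
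\[
\cR=\{(g_1,g_2,g_3)\in\cG^3:g_2g_1=g_3\}.
\]
Let $\cP$ consist of $\cG$ and of all $P\subseteq\cG$ for which there is $Q\in\cQ$ with the following two properties. First, $Q\subseteq P$. Second, for each $w\in\cW\setminus Q$ there is $i$ such that $h_i$ and $w^{-1}J^{-1}h_iw$ belong to $P$. The family $\cP$ is closed under taking supersets.

Let $\Omega=[1:n]\times\{0,1\}$, and let $\bar\omega$ be $\omega$ with its second coordinate flipped. Given arbitrary permutations $(\pi_g)_{g\in\cG}$ of $\Omega$, call $\omega$ \emph{good} if
\[
\pi_J\omega=\bar\omega,\qquad \pi_{g_2}\pi_{g_1}\omega=\pi_{g_3}\omega\ \text{ for all }(g_1,g_2,g_3)\in\cR,\qquad \{g:\pi_g\omega=\omega\}\in\cP .
\]

\emph{If the machine halts, then all points can be made good.} Take a passing action on $[1:n]$ and let it act on the first coordinate of $\Omega$. Let $J\omega=\bar\omega$. Color $[1:n]$ greedily with $2|\cW|+1$ colors, so that $j$ and $wj$ have different colors whenever $w\in\cW$ moves $j$. Let $h_i$ fix the points of color $i$ and act as $J$ on the others. If $w$ moves a point of color $i$, then $h_i$ and $w^{-1}J^{-1}h_iw$ both fix it. So every point is good.

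\emph{If the machine does not halt, then a computable fraction $\delta'>0$ of the points is always not good.} Suppose that a fraction $\beta$ is not good, and consider the action defined by the permutations assigned to the generators. The relations show that $\pi_g$ agrees with the action of $g$ outside a fraction $O(\beta)$ of the points. This follows first for the empty word, then for the inverses of the generators, and then for all $g\in\cG$ by induction on length. Take a good point $\omega$ at which they all agree. It is moved by $J$, so its set of fixing words is not $\cG$ and comes with some $Q\in\cQ$. If $w\in\cW\setminus Q$ fixed $\omega$, we would have $\omega=h_i\omega=J\omega$ for some $i$, which is false. So $\omega$ passes the test of Theorem \ref{thm:al}. Hence $\delta=O(\beta)$.

\subsection{The wiring system}
We use a set of \emph{lanes}: a lane $0$, one lane for each $g\in\cG$, and two lanes $\rho',\rho''$ for each $\rho\in\cR$. A state describes two points $\omega$ and $\bar\omega$. At each point it has a coin $u_e\in\{\pm1\}$ for every lane $e$, and a \emph{slot} $y_{e,g}\in\{\pm1\}$ for every lane $e$ and every $g\in\cG$. The set $\cA$ is defined by requiring, at both points,
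\begin{equation}\label{eq:allowed}
y_{0,J}(\omega)=u_0(\bar\omega),\qquad \{g:y_{g,g}(\omega)=u_g(\omega)\}\in\cP .
\end{equation}
Since $\cG\in\cP$, every choice of coins extends to a state.

Number the pairs $(e,g)$ by distinct integers $\iota(e,g)=0,1,2,\dots$, and let $\mu$ be a large integer. At each point we include the following demand and supply coordinates:
\[
\begin{array}{llll}
&\text{demand}&\text{supply}&\\[2pt]
\text{(W1)}&u_e&y_{e,g}&\text{repeated $\mu2^{\iota(e,g)}$ times, for each $(e,g)$;}\\
\text{(W2)}&u_0\,u_e&y_{0,g}\,y_{e,g}&\text{for each $(e,g)$ with $e\ne0$;}\\
\text{(W3)}&u_{\rho'}\,y_{\rho'',g_2}&y_{\rho',g_1}\,y_{\rho'',g_3}&\text{for each $\rho=(g_1,g_2,g_3)\in\cR$.}
\end{array}
\]
Put $\epsilon=\mu^{-4}$. The constants in $O(\cdot)$ do not depend on $\mu$.

If the machine halts, take permutations for which all points are good, and set $y_{e,g}(\omega)=u_e(\pi_g\omega)$. Then \eqref{eq:allowed} holds. Each supply at $\omega$ equals the corresponding demand at $\pi_g\omega$ in (W1) and (W2), and at $\pi_{g_1}\omega$ in (W3). So the system is solvable.

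\subsection{Recovering the permutations}
We show that an $\epsilon$-solution of length $n$ gives permutations for which all but $O(n/\mu)$ points are good. Choosing $\mu$ large in terms of $\delta'$ then proves the lemma.

\underline{Step 1: Removing the randomness.} By \eqref{eq:secret} and Marton's inequality, there is a uniform vector $\xi=(\xi_e(\omega))$, independent of $M$, with $\E\,d(U^n,\xi)=O(n/\mu^2)$. Write $A^n$ as a function of $(\xi,M,\Theta)$, where $\Theta$ is a finite random seed independent of $(\xi,M)$.

For each value of $(M,\Theta)$, consider the maximum of the left side of \eqref{eq:dist} over all couplings $(\xi,\xi')$ with uniform marginals, where $A'^n$ is the same function of $\xi'$. This maximum is nonnegative, since $\xi'=\xi$ is allowed. Its mean is at most $\epsilon n$ by \eqref{eq:dist}. So we can fix $(M,\Theta)$ such that both this maximum and $\E\,d(U^n,\xi)$ are $O(n/\mu^2)$.

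All coordinates are now functions of $\xi$. Replace each coin $u_e(\omega)$ in the demands by $\xi_e(\omega)$. This changes $O(n/\mu)$ demands in expectation. Hence, for every coupling,
\begin{equation}\label{eq:gram}
\sum_{\text{supplies }c}\E[c(\xi)c(\xi')]\le\sum_{\text{demands }b}\E[b(\xi)b(\xi')]+O(n/\mu).
\end{equation}
There are only $O(n)$ coordinates of types (W2) and (W3). Dividing by $\mu$ therefore gives
\begin{equation}\label{eq:gram1}
\sum_{e,g,\omega}2^{\iota(e,g)}\,\E\big[y_{e,g}(\omega)y'_{e,g}(\omega)-\xi_e(\omega)\xi'_e(\omega)\big]\le O(n/\mu).
\end{equation}

\underline{Step 2: Each slot copies one coin.} Obtain $\xi'$ by flipping each coordinate independently with probability $3/4$. For a slot $y$, the expectation in \eqref{eq:gram1} equals
\[
\sum_S\hat y(S)^2\Big(\big(-\tfrac12\big)^{|S|}+\tfrac12\Big)\ge\frac38\sum_{|S|\ne1}\hat y(S)^2 .
\]
By the Friedgut--Kalai--Naor theorem, we can assign to each slot a coordinate of $\xi$, called its \emph{source}, and a sign. The expected number of slots that differ from their signed sources is $O(n/\mu)$.

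\underline{Step 3: The sources form permutations.} Give a slot of type $(e,g)$ the weight $2^{\iota(e,g)}$. The \emph{load} of a coordinate of $\xi$ is the total weight of the slots that have it as their source. The \emph{capacity} of a coordinate in lane $e$ is $\sum_g2^{\iota(e,g)}$.

Let $\xi'$ agree with $\xi$ where the load exceeds the capacity, and let it be independent elsewhere. By \eqref{eq:gram1} and Step 2, the total excess load is $O(n/\mu)$. So after discarding $O(n/\mu)$ slots, no capacity is exceeded.

We claim that, after discarding $O(n/\mu)$ more slots, the slots of each type $(e,g)$ have distinct sources, all in lane $e$. We use downward induction on $\iota=\iota(e,g)$. Call a coordinate \emph{regular} if it is the source of a remaining slot of every heavier type belonging to its lane. By the induction hypothesis, all but $O(n/\mu)$ coordinates are regular. After subtracting those slots, a regular coordinate has capacity less than $2^{\iota+1}$ if it is in lane $e$, and less than $2^\iota$ otherwise. So it is the source of at most one slot of type $(e,g)$, and of none unless it is in lane $e$. Each irregular coordinate is the source of $O(1)$ slots, and we discard those of type $(e,g)$. This proves the claim.

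Extend these injections to permutations $\pi_{e,g}$ of $\Omega$. With suitable fixed signs, the identities
\begin{equation}\label{eq:ideal}
y_{e,g}(\omega)=\pm\xi_e(\pi_{e,g}\omega),\qquad u_e(\omega)=\xi_e(\omega)
\end{equation}
then have $O(n/\mu)$ exceptions in expectation.

\underline{Step 4: The relations hold.} Under \eqref{eq:ideal}, each demand or supply of type (W2) or (W3) is, up to sign, the product of a \emph{pair} of coordinates from two different lanes. Fix one supply of type (W2) or (W3) and let $\omega$ vary. The resulting pairs are disjoint. Call such a pair \emph{unmatched} if it is not the pair of any demand.

Let $\xi'=\xi\odot\zeta$, where $\zeta$ is independent of $\xi$ and uniform subject to being constant on each unmatched pair. For every function $y$,
\[
\E[y(\xi)y(\xi')]=\sum_{S\text{ a union of unmatched pairs}}\hat y(S)^2\ge0 .
\]
In \eqref{eq:gram}, the demands of type (W1) contribute exactly zero, and the other demands contribute $O(n/\mu)$. Every supply contributes a nonnegative amount. The unmatched supplies contribute at least their number, minus $O(n/\mu)$. So there are $O(n/\mu)$ unmatched pairs.

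The only demands on the lanes $\{0,e\}$ use two coins at the same point. Hence $\pi_{e,g}$ agrees with $\pi_g:=\pi_{0,g}$ outside $O(n/\mu)$ points. The only demands on the lanes $\{\rho',\rho''\}$ are those of (W3) for $\rho$. Hence $\pi_{\rho'',g_3}$ agrees with $\pi_{\rho'',g_2}\pi_{\rho',g_1}$ outside $O(n/\mu)$ points. So $\pi_{g_3}\omega=\pi_{g_2}\pi_{g_1}\omega$ holds for all relations, outside $O(n/\mu)$ points.

\underline{Step 5: The remaining conditions hold.} Suppose that $\pi_J\omega\ne\bar\omega$. Then the right sides of \eqref{eq:ideal} violate the first condition of \eqref{eq:allowed} at $\omega$ with probability $1/2$. Suppose next that $P=\{g:\pi_{g,g}\omega=\omega\}\notin\cP$. Different lanes are independent, so with probability at least $2^{-|\cG|}$ those values have $y_{g,g}(\omega)\ne u_g(\omega)$ for all $g\notin P$. They then violate the second condition, because $\cP$ is closed under supersets.

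The actual states always satisfy \eqref{eq:allowed}, so both cases occur at only $O(n/\mu)$ points. Since $\pi_{g,g}$ agrees with $\pi_g$ outside $O(n/\mu)$ points, all but $O(n/\mu)$ points are good. This completes the proof of Lemma \ref{le:wiring}.

\end{document}
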